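\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{main}{Main Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\R}{{\mathcal R}}

\title[Divergence of the Bergman expansion]
{Divergence of the Bergman kernel expansion for algebraic K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The coefficients $b_m$ of the Tian--Yau--Zelditch expansion of a real
analytic K\"ahler metric are known to be bounded by $C^m m!$. We show
that this order of growth is attained on every polarized manifold. For
projective curves and hypersurfaces with the induced metric we decide
convergence completely: apart from rational curves of constant
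curvature, hyperplanes and round quadrics, the expansion diverges
factorially at almost every point. The divergence is produced at complex
points where the analytic continuation of the metric degenerates.
Potential theory carries it back to the real points.
\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to establish the following result.

\begin{main}
Each of the following K\"ahler metrics is of factorial type. In
particular its Bergman expansion diverges at almost every point.
\begin{enumerate}
\item[(a)] Any rational metric of non-constant curvature on a compact
Riemann surface.
\item[(b)] The restriction of the Fubini--Study metric to any smooth
hypersurface of $\PP^{n+1}$, other than a hyperplane or a unitary image
of the quadric $\sum z_j^2=0$.
\item[(c)] The restriction of the Fubini--Study metric to $A(X)$, where
$X\subset\PP^N$ is any connected non-linear projective manifold and
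$A\in GL_{N+1}(\C)$ lies outside a proper real algebraic subset
depending on $X$.
\end{enumerate}
For the metrics excluded in (a) and (b) the expansion has only finitely
many non-zero terms.
\end{main}

Let us explain the terms. Consider a Hermitian line bundle $L$ on a
compact complex manifold $X$ of dimension $n$, with positive curvature
form $\omega\in c_1(L)$. Let $(s_j)$ be a basis of $H^0(X,L^k)$ which is
orthonormal for the volume form $\omega^n/n!$. By the work of Tian
\cite{Ti}, Catlin \cite{Ca} and Zelditch \cite{Ze},
\[
\sum_j |s_j(x)|^2\sim k^n\left(1+\frac{b_1(x)}{k}+\frac{b_2(x)}{k^2}
+\cdots\right)\qquad (k\to\infty).
\]
This is the \emph{Bergman expansion}. Its coefficients are local
invariants of $\omega$, so they are defined for every K\"ahler metric. We
say that $\omega$ is of \emph{factorial type} if
\[
0<\limsup_{m\to\infty}\left(\frac{|b_m(x)|}{m!}\right)^{1/m}<\infty
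\qquad\text{for almost every }x\in X.
\]
A real analytic metric $g(z,\bar z)$ has a \emph{polarization} $g(x,y)$,
holomorphic near the diagonal $\{(x,\bar x)\}$ of $X\times\overline X$.
The metric is \emph{rational} if its polarization extends meromorphically
to $X\times\overline X$. Every metric induced by a projective embedding
is rational.

The size of the coefficients of an analytic metric has been studied from
above. Hezari, Lu and Xu \cite{HLX} proved $|b_m|\le C^m (m!)^2$. The
bound $|b_m|\le C^m m!$ is due to Rouby, Sj\"ostrand and V\~u Ng\d{o}c
\cite{RSV} and to Deleporte \cite{De}; see \cite{Ch,HX} for other proofs.
The vanishing of the coefficients is related to the logarithmic term of
the Szeg\H{o} kernel and has also received attention \cite{LT,EXX}.
These results leave undecided whether the factor $m!$ is needed, and for
which metrics the series converges. We have not found in the literature
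a compact analytic K\"ahler manifold for which divergence is proved.

The Main Theorem provides explicit ones, such as the Fermat cubic curve,
quartic surface and quintic threefold. It also shows that the bound
$C^m m!$ is sharp for typical metrics in every polarization.

\begin{cor}\label{cor:pencil}
Let $L$ be an ample line bundle on a connected projective manifold $X$.
There is a real analytic K\"ahler form $\omega_1\in c_1(L)$ with the
following property. For every real analytic K\"ahler form $\omega_0$ on
$X$, the form $(1-s)\omega_0+s\omega_1$ is of factorial type for almost
every $s\in[0,1]$.
\end{cor}

The cause of the divergence is not visible on $X$. When the polarization
is continued away from the diagonal, it usually degenerates along a
hypersurface. We call the well-behaved points of such a hypersurface
\emph{turning points} (definition \ref{def:turn}). The Main Theorem is
deduced from a criterion which requires neither compactness nor
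algebraicity.

\begin{pro}\label{pro:crit}
Let $\omega$ be a real analytic K\"ahler metric on a connected manifold.
If some meromorphic continuation of its polarization has a turning point,
then $\omega$ is of factorial type.
\end{pro}

The proof has three steps. First, a lower bound for the $b_m$ on one
compact set of complex points implies a lower bound at almost every real
point. This rests on the fact that $b_m$ is essentially a polynomial of
degree $O(m)$ in the metric. The use of potential theory for polynomial
families of linearly growing degree is due to P\'erez-Marco
\cite{PM1,PM2}, who applied it to linearizations and normal forms.

Second, near a turning point the metric can be rescaled to a model
$(x+y)^r\,dx\,dy$, multiplied by a flat factor. The maximum principle
bounds the $b_m$ from below by the coefficients $\beta_m$ of the model.

Third, the reproducing property in the model takes the form
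$I\cdot M=\text{constant}$. Here $I$ is an explicit Laplace integral and
$M$ depends linearly on the $\beta_m$. This is a formal counterpart of
Nagel's formula for tube domains \cite{Na}, which Christ and Geller
\cite{CG} used to disprove analytic hypoellipticity. The Borel transform
of $I$ is holomorphic in a half-plane. If the $\beta_m$ grew slowly, that
of $M$ would be holomorphic in the opposite half-plane. Then the Borel
transform of $I$ would be entire, and we check that it is not.

We do not classify all the analytic metrics with a convergent expansion.
Section \ref{sec:rem} states what remains open.

\section{Standard facts}

We write
$\omega=\frac{i}{2\pi}\sum g_{jl}\,dz_j\wedge d\bar z_l$, where
$g_{jl}=\partial^2\phi/\partial z_j\partial\bar z_l$ for a local
potential $\phi$. If $\phi$ is real analytic, its polarization is the
holomorphic function $\psi(x,y)$ with $\psi(z,\bar z)=\phi(z)$. We need
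three known results.

\begin{pro}[\cite{Lu,Xu}]\label{pro:lu}
Let $R$ be the curvature tensor. The function $b_m$ is a linear
combination of complete contractions of tensors
\[
\nabla^{p_1}R\otimes\cdots\otimes\nabla^{p_l}R,
\qquad \textstyle\sum_i (p_i+2)=2m,
\]
with universal coefficients that do not depend on the dimension.
\end{pro}

\begin{pro}[\cite{RSV,De,HX}]\label{pro:upper}
Let $\phi$ be a real analytic K\"ahler potential near $z_0$. There are a
neighborhood of $(z_0,\bar z_0)$ and a constant $C$ such that the
polarizations of the $b_m$ satisfy $|b_m(x,y)|\le C^m m!$ in that
neighborhood for all $m\ge1$.
\end{pro}

The next statement is the local reproducing property of Berman,
Berndtsson and Sj\"ostrand, applied to the constant function $1$.

\begin{pro}[{\cite[\S2]{BBS}}]\label{pro:bbs}
Let $\phi\ge0$ be a real analytic K\"ahler potential near $z_0\in\C$,
with $\phi(z_0)=0$. Let $\chi$ be a cut-off function with small support,
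equal to $1$ near $z_0$. Then for every $N$
\[
k\int\chi(z)\,e^{k(\psi(z_0,\bar z)-\phi(z))}
\sum_{m=0}^{N}b_m(z_0,\bar z)k^{-m}\ \omega=1+O(k^{-N}).
\]
\end{pro}

\begin{defi}
A \emph{complex metric} on an open subset of $\C^n\times\C^n$ is an
invertible holomorphic matrix $g(x,y)$ which is locally of the form
$(\psi_{x_jy_l})$. We define $b_m[g]$ by the formula of proposition
\ref{pro:lu}, with $x,y$ in place of $z,\bar z$. We also write
$b_m[\psi]$.
\end{defi}

The transformation rules of the connection and of the curvature do not
use the relation $y=\bar x$. Hence, for $c\in\C^*$ and a local
biholomorphism $\Psi(x,y)=(\Psi_1(x),\Psi_2(y))$,
\begin{equation}\label{equ:inv}
b_m[c\,\Psi^*g]=c^{-m}\,b_m[g]\circ\Psi .
\end{equation}
Taking the product with a flat metric does not change $b_m$.

\begin{lem}\label{lem:deg}
Suppose that $g_s$ depends affinely on $s\in\C^p$. At any given point,
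$(\det g_s)^{3m}\,b_m[g_s]$ is a polynomial in $s$ of degree at most
$(3n+2)m$.
\end{lem}

\begin{proof}
By induction on $p_i$, each component of $\nabla^{p_i}R$ with all indices
lowered is a sum of products of $q_i\le p_i+2$ derivatives of entries of
$g$ and $q_i-1$ entries of $g^{-1}$. A complete contraction introduces
$\sum(p_i+4)/2=m+l$ more entries of $g^{-1}$. So each term of $b_m$
contains at most $2m$ derivatives of entries of $g$ and at most $3m$
entries of $g^{-1}$. The lemma follows from Cramer's rule.
\end{proof}

\section{Polynomial dependence}

We use Bernstein's inequality in the following form. Given a cube in
${\mathbb R}^p$ and a compact set $K\subset\C^p$, there is a constant $C$
such that every polynomial of degree at most $D$ that is bounded by $1$
on the cube is bounded by $C^D$ on $K$. It allows us to extend
proposition \ref{pro:upper} to complex metrics.

\begin{lem}\label{lem:upper}
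Let $g$ be a complex metric. Every point has a neighborhood in which
$|b_m[g]|\le C^m m!$ for some $C$ and all $m\ge1$.
\end{lem}

\begin{proof}
Move the point to the origin. After a linear change of the variable $y$
we can take a potential $\psi=x\cdot y+\eta$, where $\eta$ vanishes to
order $3$. Put $\eta^*(x,y)=\overline{\eta(\bar y,\bar x)}$ and
\[
\psi_s=x\cdot y+s_1\frac{\eta+\eta^*}{2}+s_2\frac{\eta-\eta^*}{2i}.
\]
Then $\psi=\psi_{(1,i)}$. For real $s$, the function $\psi_s$ is the
polarization of a K\"ahler potential near $0$. Choose a polydisc $V$
centered at $0$ in which $1/2\le|\det (\psi_s)_{xy}|\le2$ whenever
$|s_1|,|s_2|\le1$. The sets
\[
F_j=\{s\in[-1,1]^2:\ |b_m[\psi_s]|\le j^m m!\text{ in }j^{-1}V
\text{ for all }m\ge1\}
\]
are closed, and they cover $[-1,1]^2$ by proposition \ref{pro:upper}. By
Baire's theorem some $F_j$ contains a square. For each point of
$j^{-1}V$, lemma \ref{lem:deg} and Bernstein's inequality give the
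required bound at $s=(1,i)$, with a constant independent of the point.
\end{proof}

The next proposition is a version of the dichotomy of \cite{PM1,PM2}.

\begin{pro}\label{pro:dich}
Let $f_m$ be holomorphic functions on a connected complex manifold $Y$
which satisfy bounds $|f_m|\le C^m m!$ locally. Suppose that
\[
\limsup_{m\to\infty}\left(\frac{\max_K|f_m|}{m!}\right)^{1/m}>0
\]
for some compact set $K\subset Y$. Then
$\limsup_m(|f_m|/m!)^{1/m}>0$ outside a pluripolar subset of $Y$.
\end{pro}

\begin{proof}
The functions $u_m=m^{-1}\log(|f_m|/m!)$ are plurisubharmonic and locally
uniformly bounded above. They do not tend to $-\infty$ uniformly on $K$.
Since $Y$ is connected, a subsequence $u_{m_j}$ converges in
$L^1_{\rm loc}$ to a plurisubharmonic function $u\not\equiv-\infty$, and
$u$ is the upper semicontinuous regularization of $\limsup_j u_{m_j}$
(see \cite[Theorem 4.1.9]{Ho}). By the theorem of Bedford and Taylor on
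negligible sets \cite{BT}, $\limsup_j u_{m_j}=u$ outside a pluripolar
set. The set $\{u=-\infty\}$ is pluripolar too.
\end{proof}

\section{Turning points}

Let $\omega$ be a real analytic K\"ahler metric on a connected manifold
$X$. A \emph{meromorphic continuation} of its polarization consists of
a connected manifold $\Omega$ and an extension of $g$ to a meromorphic
tensor on $\Omega$. We require $\Omega$ to be spread over
$X\times\overline X$ by a local biholomorphism and to contain a
neighborhood of the diagonal. Let $\Omega^*$ be the complement of the
poles of $g$ and $g^{-1}$. It is connected, it contains the diagonal, and
$g$ is a complex metric on it. By (\ref{equ:inv}) the $b_m[g]$ are
holomorphic functions on $\Omega^*$.

\begin{defi}\label{def:turn}
Let $q\in\Omega$, and let $h$ be holomorphic near $q$ with $h(q)=0$. We
call $q$ a \emph{turning point of order $r$} in the following two
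situations.
\begin{itemize}
\item $n=1$ and $r\in{\mathbb Z}\setminus\{0,-2\}$. Near $q$, the
function $g$ is a unit times $h^r$, and $h_x(q)h_y(q)\ne0$.
\item $n\ge2$ and $r\ge1$. Near $q$, the matrix $g$ is holomorphic and
$\det g$ is a unit times $h^r$. The matrix $g(q)$ has corank one. The
form $dh(q)$ vanishes neither on its kernel in the $x$-space nor on its
kernel in the $y$-space.
\end{itemize}
\end{defi}

Throughout the paper $d=r+2$. Consider the one-dimensional \emph{model
metric} $(x+y)^r$. Equation (\ref{equ:inv}), applied to translations and
dilations, gives
\begin{equation}\label{equ:beta}
b_m[(x+y)^r]=\beta_m\,(x+y)^{-dm}
\end{equation}
for constants $\beta_m$ that depend only on $r$, with $\beta_0=1$.

\begin{lem}\label{lem:nf}
Let $q$ be a turning point of order $r$, with $n\ge2$. There are
coordinates $x=(x_1,x')$, $y=(y_1,y')$ centered at $q$ and a potential
$\psi$ such that
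\[
\psi=F_0(x_1,y_1)+x'\cdot y'+(\text{terms of weight}>d).
\]
Here $x_1,y_1$ have weight $1$, the variables $x',y'$ have weight $d/2$,
and $F_0$ is homogeneous of degree $d$ with
$(F_0)_{x_1y_1}=(x_1+y_1)^r$.
\end{lem}

\begin{proof}
Choose a potential with $\psi(x,0)=\psi(0,y)=0$, and linear coordinates
in which $g(q)={\rm diag}(0,1,\dots,1)$. Now replace $y'$ by
$\psi_{x'}(0,y)$ and $x'$ by $\psi_{y'}(x,0)$. Both changes are tangent
to the identity, so afterwards
\[
\psi_{x'}(0,y)=y',\qquad \psi_{y'}(x,0)=x'.
\]
Therefore
\[
\psi=F(x_1,y_1)+x'\cdot A(x_1,y_1)+y'\cdot B(x_1,y_1)+x'\cdot y'+E,
\]
where $F$, $A$ and $B$ are divisible by $x_1y_1$. Every monomial of $E$
has degree at least $2$ in $(x',y')$ and total degree at least $3$, so
it has weight greater than $d$.

Let $a$ be the smallest order of vanishing of a component of $A$ or $B$.
We claim that $a\ge r+1$. The Schur complement
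\[
S=\psi_{x_1y_1}-\psi_{x_1y'}(\psi_{x'y'})^{-1}\psi_{x'y_1}
\]
is a unit times $\det g$, hence a unit times $h^r$. So its first
derivatives vanish to order at least $r-1$ at $q$. On the plane
$x'=y'=0$ we have $\psi_{x_1y'}=B_{x_1}$ and $\psi_{x'y_1}=A_{y_1}$,
which vanish to order at least $a-1$. Thus on this plane
\[
S_{x'}=A_{x_1y_1}+O_{a-1},\qquad
S_{y'}=B_{x_1y_1}+O_{a-1},\qquad
S=F_{x_1y_1}+O_{2a-2},
\]
where $O_j$ denotes terms of order at least $j$. Suppose $a<\infty$.
Since $x_1y_1$ divides $A$ and $B$, some component of $A_{x_1y_1}$ or
$B_{x_1y_1}$ has order exactly $a-2$. Hence $a-2\ge r-1$, as claimed.

Since $r+1>d/2$, the terms $x'\cdot A$ and $y'\cdot B$ have weight
greater than $d$. Since $2a-2\ge r+1$, we also obtain
\[
F_{x_1y_1}=c\,\big(h_{x_1}(q)x_1+h_{y_1}(q)y_1\big)^r+O_{r+1}
\]
with $c\neq0$. The numbers $h_{x_1}(q)$ and $h_{y_1}(q)$ are non-zero by
hypothesis. Rescaling $x_1$ and $y_1$ turns the leading term into
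$(x_1+y_1)^r$.
\end{proof}

\begin{pro}\label{pro:max}
Suppose that $\Omega$ contains a turning point of order $r$. There are a
compact set $K\subset\Omega^*$ and a constant $c>0$ such that
\[
\max_K|b_m[g]|\ge c^m|\beta_m|\qquad\text{for all }m.
\]
\end{pro}

\begin{proof}
If $n=1$, a linear choice of coordinates at the turning point gives
$g=(x+y+O_2)^r(1+O_1)$; here we use $d\neq0$. Put
$\Psi_\tau(x,y)=(\tau x,\tau y)$ and $e=d$. If $n\ge2$, take the
coordinates of lemma \ref{lem:nf} and put
\[
\Psi_\tau(x,y)=(\tau^2x_1,\tau^dx',\tau^2y_1,\tau^dy'),\qquad e=2d.
\]
Let $q_0$ be the point $x_1=y_1=1/2$, $x'=y'=0$. In both cases
$g_\tau=\tau^{-e}\Psi_\tau^*g$ extends holomorphically to $\tau=0$ near
$q_0$. Its value $g_0$ is the product of the model metric and a flat
metric.

Choose $\tau_0>0$ such that $g_\tau$ is a complex metric near $q_0$ for
$|\tau|\le\tau_0$. This choice does not involve $m$. By (\ref{equ:inv}),
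\[
b_m[g_\tau](q_0)=\tau^{em}\,b_m[g](\Psi_\tau(q_0))
\qquad(0<|\tau|\le\tau_0).
\]
The left hand side is holomorphic for $|\tau|\le\tau_0$ and equals
$\beta_m$ at $\tau=0$. The maximum principle gives the result with
$K=\{\Psi_\tau(q_0):|\tau|=\tau_0\}$ and $c=\tau_0^{-e}$.
\end{proof}

\section{The model metrics}

The aim of this section is the following lower bound.

\begin{pro}\label{pro:model}
For every $r\in{\mathbb Z}\setminus\{0,-2\}$ we have
$\limsup_m(|\beta_m|/m!)^{1/m}>0$.
\end{pro}

Define $\Phi$ by $\Phi''(t)=t^r$ and $\Phi(1)=\Phi'(1)=0$. Thus
\[
\Phi(t)=\frac{t^d-dt+d-1}{d(d-1)}\quad(d\ne1),\qquad
\Phi(t)=t\log t-t+1\quad(d=1).
\]
Recall that $d\ne0,2$. For $d\ne1$ the critical points of $\Phi$ are the
roots $\xi$ of $\xi^{d-1}=1$. They are simple, and their critical values
$(1-\xi)/d$ are pairwise distinct. Let $t(w)$ be the germ determined by
\[
\Phi(t(w))=w^2,\qquad t(0)=1,\qquad t'(0)=\sqrt2 ,
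\]
and put $p(w)=\Phi'(t(w))$.

\begin{lem}\label{lem:half}
There is $\delta>0$ such that $t(w)$ extends to a holomorphic function
without zeros in $W=\{w:w^2\in H\}$, where
$H=\{\zeta:{\rm Re}(d\zeta)<\delta\}$. The function $p$ extends
holomorphically to $W$ as well.
\end{lem}

\begin{proof}
Suppose $d\ne1$. Let $\Sigma$ consist of the critical values and of
$1/d$, which is $\Phi(0)$ when $d>0$. Then $\Phi:\C^*\to\C$ is a covering
over $\C\setminus\Sigma$. For $d=1$ use the variable $v=\log t$. The map
$\Phi=(v-1)e^v+1$ is a covering over the complement of $\Sigma=\{0,1\}$.

In all cases the non-zero points of $\Sigma$ satisfy
${\rm Re}(d\zeta)>0$. So $H\cap\Sigma=\{0\}$ for small $\delta$. The
domain $W$ is star-shaped, so the fundamental group of $W\setminus\{0\}$
is generated by a small loop around $0$. The germ $t(w)$ is single-valued
along this loop. Hence the map $w\mapsto w^2$ lifts through $\Phi$ on all
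of $W$.
\end{proof}

\begin{lem}\label{lem:notentire}
The germ $f(w)=p(w)-p(-w)$ does not extend to an entire function.
\end{lem}

\begin{proof}
If $d=1$, let $w$ decrease from $0$ to $-1$. Then $t(w)\to0$ and
$t(-w)\to e$. Since $p=\log t$, we get $f(w)\to-\infty$.

Suppose $d\ne1$. The algebraic function $t(w)$ is not a polynomial. For
$d\ge3$ this follows by comparing degrees in $\Phi(t(w))=w^2$. For $d<0$
it follows because a non-constant polynomial has a zero. Hence $t$ has a
singular point $w_0\ne0$ on its circle of convergence, and $t(w_0)$ is a
critical point $\xi$ of $\Phi$.

If $t(-w_0)\ne\xi$, then $t(-w_0)$ is not critical, because the critical
values are distinct. So $p(-w)$ is holomorphic at $w_0$. On the other
hand $p(w)$ is ramified at $w_0$, since $\Phi''(\xi)\ne0$. Thus $f$ is
ramified at $w_0$.

If $t(-w_0)=\xi$, then $t(w)$ and $t(-w)$ are the two solutions of
$\Phi(t)=w^2$ near $\xi$. A loop around $w_0$ exchanges them and changes
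$f$ into $-f$. As $f'(0)=2\sqrt2\ne0$, the function $f$ is again ramified.
\end{proof}

Write $(1/2)_j=\Gamma(j+1/2)/\Gamma(1/2)$. To a germ
$u=\sum u_lw^l$ we attach the formal series
\[
G_\pm(u)=\sum_{j\ge0}(\pm1)^j\,(1/2)_j\,u_{2j}\,k^{-j}.
\]
Up to a constant multiple of $k^{-1/2}$, these are the Laplace expansions
of $\int e^{\mp kw^2}u(w)\,dw$ along the real and the imaginary axis
respectively. Define
\[
I=G_+(p'),\qquad
M=\sum_{m\ge0}\beta_m\,k^{-m}\,G_-\big(t^{-dm}\,t'\big).
\]
Both series have constant term $\sqrt2$.

\begin{lem}\label{lem:IM}
We have $I\cdot M=2$ in $\C[[1/k]]$.
\end{lem}

\begin{proof}
Apply proposition \ref{pro:bbs} to $\phi(z)=\Phi(z+\bar z)$ and
$z_0=1/2$. The polarization of this metric is the model. By
(\ref{equ:beta}), the integrand is, up to a constant and the cut-off, the
restriction to $y=\bar z$ of the holomorphic form
\[
e^{k(\Phi(1/2+y)-\Phi(z+y))}
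\sum_{m=0}^N\beta_mk^{-m}(1/2+y)^{-dm}\,\Phi''(z+y)\,dz\wedge dy .
\]
The phase has a non-degenerate critical point at $(1/2,1/2)$. For
$\bar y=z=1/2+a+ib$ its real part is $-(3a^2+b^2)/2+O_3$. Hence the
method of stationary phase applies \cite[Theorem 7.7.5]{Ho}. The
resulting expansion is invariant, up to sign, under holomorphic changes
of variables.

Introduce $w_1,w_2$ by $1/2+y=t(w_1)$ and $z+y=t(w_2)$. Up to sign the
form becomes
\[
e^{kw_1^2}\sum_{m=0}^N\beta_mk^{-m}t(w_1)^{-dm}t'(w_1)\,dw_1
\ \wedge\ e^{-kw_2^2}p'(w_2)\,dw_2 .
\]
The variables are separated. Since $N$ is arbitrary, proposition
\ref{pro:bbs} says that a non-zero constant multiple of $M\cdot I$ is
equal to $1$. The constant terms determine the multiple.
\end{proof}

For $a=\sum a_jk^{-j}$ we use the Borel transform
\[
\B a(\zeta)=\sum_{j\ge0}\frac{a_j}{(1/2)_j}\,\zeta^j .
\]
Let $U\subset\C$ be a domain that is star-shaped with respect to $0$.
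Denote by $\R(U)$ the set of series $a$ such that $\B a$ converges near
$0$ and extends holomorphically to $U$. The following properties are
classical; we include the proof.

\begin{lem}\label{lem:borel}
Let $a\in\R(U)$.
\begin{enumerate}
\item For $m\ge1$ we have $k^{-m}a\in\R(U)$. If $K\subset U$ is compact,
star-shaped and contained in $\{|\zeta|\le\rho\}$, then
\[
\max_K|\B(k^{-m}a)|\le\frac{2\rho^m}{(m-1)!}\max_K|\B a| .
\]
\item If $a_0\ne0$ then $1/a\in\R(U)$.
\end{enumerate}
\end{lem}

\begin{proof}
All the integral formulas below are checked on monomials by means of the
Beta integral. Part (1) follows from
\[
\B(k^{-m}a)(\zeta)=\frac{\zeta^m}{(m-1)!}
\int_0^1(1-\sigma)^{m-1}\sigma^{-1/2}\,\B a(\sigma\zeta)\,d\sigma .
\]
For (2), put $\check a=\sum a_j\zeta^j/j!$. We have
\[
\check a(\zeta)=\frac1\pi\int_0^1
\frac{\B a(\sigma\zeta)}{\sqrt{\sigma(1-\sigma)}}\,d\sigma,\qquad
\B a(\zeta)=\Big(\zeta\frac{d}{d\zeta}+\frac12\Big)
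\int_0^1\frac{\check a(\sigma\zeta)}{\sqrt{1-\sigma}}\,d\sigma .
\]
So $a\in\R(U)$ if and only if $\check a$ extends to $U$. We may assume
$a=1-c$ with $c_0=0$. Then $1/a=\sum c^l$, and the derivative of
$(c^l)^{\vee}$ is the $l$-fold convolution of $\check c\,'$ along the
segment $[0,\zeta]$. On a compact star-shaped set this convolution is
bounded by $C^l\rho^{l-1}/(l-1)!$. Hence the sum converges locally
uniformly in $U$.
\end{proof}

\begin{proof}[Proof of proposition \ref{pro:model}]
For any germ $u$ we have
\begin{equation}\label{equ:even}
\B G_\pm(u)(\pm w^2)=\frac{u(w)+u(-w)}{2}.
\end{equation}
So, if $u$ is holomorphic in $W$, then $G_+(u)\in\R(H)$ and
$G_-(u)\in\R(-H)$. By lemma \ref{lem:half} we get $I\in\R(H)$.

Suppose that $(|\beta_m|/m!)^{1/m}\to0$. Let $K\subset-H$ be compact and
star-shaped. Since $t$ has no zeros in $W$, equation (\ref{equ:even})
gives $|\B G_-(t^{-dm}t')|\le C^{m+1}$ on $K$. By lemma
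\ref{lem:borel}(1), the Borel transform of the $m$-th term of $M$ is at
most
\[
2\,C^{m+1}\rho^m\,\frac{|\beta_m|}{(m-1)!}
\]
on $K$, for $m\ge1$. These bounds are summable. Hence $M\in\R(-H)$, and
then $I=2/M\in\R(-H)$ by lemmas \ref{lem:IM} and \ref{lem:borel}(2).

The half-planes $H$ and $-H$ cover $\C$, and they meet in a strip that
contains $0$. Therefore $\B I$ is entire. But (\ref{equ:even}) gives
$f'(w)=2\,\B I(w^2)$. This contradicts lemma \ref{lem:notentire}.
\end{proof}

\section{Completion of the proof of the Main Theorem}

\begin{proof}[Proof of proposition \ref{pro:crit}]
The functions $b_m[g]$ are holomorphic on the connected manifold
$\Omega^*$. By lemma \ref{lem:upper} and propositions \ref{pro:max} and
\ref{pro:model}, they satisfy the hypotheses of proposition
\ref{pro:dich}. So $\limsup(|b_m|/m!)^{1/m}$ is finite everywhere and
positive outside a pluripolar set. The diagonal is locally biholomorphic
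to ${\mathbb R}^{2n}\subset\C^{2n}$, and a pluripolar set meets
${\mathbb R}^{2n}$ in a set of Lebesgue measure zero.
\end{proof}

It remains to find turning points. For a rational metric on a compact
manifold we take $\Omega=X\times\overline X$. We shall use the following
observation twice. An irreducible divisor of $\Omega$ which does not
project onto $X$ has the form $V\times\overline X$, so it meets the
diagonal. The same holds for the other factor. Hence
\begin{equation}\label{equ:dom}
\text{every component of the divisor of $\det g$ projects onto both
factors.}
\end{equation}

\begin{proof}[Proof of part (a)]
The polarization is a meromorphic section of
$K_X\boxtimes K_{\overline X}$. By (\ref{equ:dom}), a general point of a
component of its divisor is a turning point, unless that component has
multiplicity $-2$.

Suppose there is no turning point. Then the divisor of $g$ is $-2C$,
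where $C$ is effective and reduced. Let $\gamma$ be the genus of $X$.
Restricting to general fibers of the two projections, we see that $C$
has degree $1-\gamma$ on each of them.

If $\gamma=1$, then $C$ is empty by (\ref{equ:dom}). So $g$ is a
holomorphic section of a trivial bundle, and the metric is flat.
Otherwise $\gamma=0$ and $C$ has bidegree $(1,1)$. Then $g=Q^{-2}$ with
$Q=a_0+a_1x+a_2y+a_3xy$. Since
$(\log Q)_{xy}=(a_0a_3-a_1a_2)Q^{-2}$, the curvature is constant.
\end{proof}

Now let $X\subset\PP^N$ be a connected projective manifold with the
induced metric. For $x\in X$ let $T_x\subset\PP^N$ be the projective
tangent space. Its Hermitian orthogonal $T_x^\perp$ is a linear space of
dimension $N-n-1$.

\begin{pro}\label{pro:proj}
Suppose that $X$ is not linear and that $T_x^\perp\cap X=\emptyset$ for
some $x\in X$. Then the induced metric is of factorial type.
\end{pro}

\begin{proof}
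By part (a) and its proof, or by the argument below with $n=1$, it is
enough to produce a turning point. Let $s(x)$ be a local holomorphic lift
of $X$ to $\C^{N+1}$. A potential of the polarization is $\psi=\log P$,
where
\[
P(x,y)=\sum_j s_j(x)\,\overline{s_j(\bar y)} .
\]
For fixed $x$ consider
\[
\pi_x:\ y\mapsto[P:P_{x_1}:\cdots:P_{x_n}](x,y)\in\PP^n .
\]
This is the linear projection of $\overline X$ whose center is the
conjugate of $T_x^\perp$. The set $U$ of those $x$ for which the center
misses $\overline X$ is Zariski open, and it is non-empty by hypothesis.
For $x\in U$ the map $\pi_x$ is finite, of degree $\deg X\ge2$.

Over the affine chart $\C^n$ the map $\pi_x$ is $y\mapsto\psi_x(x,y)$.
It is defined on the connected set $\{y:P(x,y)\neq0\}$, and its Jacobian
is $\det g$. Since $\C^n$ is simply connected, this Jacobian vanishes
somewhere. Thus the zero divisor of $\det g$ has a component $Z$ which is
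not contained in $\{P=0\}$. Let $r\ge1$ be its multiplicity.

By (\ref{equ:dom}), a general point $q$ of $Z$ lies in
$U\times\overline U$. Near $q$ the divisor $Z$ is smooth, with an
equation $h=0$, and $\det g$ is a unit times $h^r$. The map
$\Pi_1(x,y)=(x,\psi_x(x,y))$ has finite fibers near $q$. So its
restriction to $Z$ is an immersion at a general point. Its differential
has kernel
\[
\{(0,v):\ g(q)v=0\},
\]
which is non-zero. Therefore this kernel is a line, and it is transverse
to $Z$. Complex conjugation exchanges the two factors, so the same
argument applies to $\Pi_2(x,y)=(y,\psi_y(x,y))$ and to the other kernel
of $g(q)$. Hence $q$ is a turning point, and proposition \ref{pro:crit}
applies.
\end{proof}

\begin{proof}[Proof of parts (b) and (c)]
Let $X=\{F=0\}$ be a smooth hypersurface of degree $e\ge2$. Then
$T_x^\perp$ is the single point $[\overline{\nabla F(x)}]$. Suppose that
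the hypothesis of proposition \ref{pro:proj} fails. Then $X$ contains the
conjugate of its dual variety, which is a hypersurface of degree
$e(e-1)^n$. So the two coincide and $e=2$. After a unitary change of
coordinates, $F=\sum a_jz_j^2$ with $a_j>0$ (Takagi's factorization). The
conjugate of the dual is $\sum z_j^2/a_j=0$. Hence all the $a_j$ are
equal. This proves (b).

For (c), replacing $X$ by $A(X)$ amounts to replacing the standard
Hermitian form by $A^*A$. Fix $x\in X$. The linear spaces of dimension
$N-n-1$ that meet $X$ form a proper algebraic subset of the
Grassmannian. The orthogonal of $T_x$ for $A^*A$ depends real
algebraically on $A$, and every complement of $T_x$ is obtained for some
$A$. So proposition \ref{pro:proj} applies for all $A$ outside a proper
real algebraic subset.

Finally, the metrics excluded in (a) and (b) are locally homogeneous, so
their coefficients $b_m$ are constant. After scaling we may assume
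$\omega\in c_1(L)$. Integration of the Bergman expansion over $X$ gives
$\dim H^0(X,L^k)$, which is a polynomial in $k$ for large $k$. Hence
$b_m=0$ for $m>n$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:pencil}]
Embed $X$ by a power $L^j$, with non-linear image. By part (c) there is
an induced metric of factorial type in $c_1(L^j)$. Let $\omega_1$ be this
metric divided by $j$, and let $g_s$ be the matrix of
$(1-s)\omega_0+s\omega_1$.

Fix a point $x$ at which the coefficients of $\omega_1$ grow factorially.
Consider the functions $f_m(s)=b_m[g_s](x,\bar x)$ on the connected set
\[
Y=\{s\in\C:\ \det g_s(x,\bar x)\ne0\}.
\]
By proposition \ref{pro:upper} and Baire's theorem, a bound
$|f_m|\le C^m m!$ holds on some subinterval of $[0,1]$. By lemma
\ref{lem:deg} and Bernstein's inequality, such bounds hold locally on
$Y$. Proposition \ref{pro:dich} with $K=\{1\}$ gives factorial growth at
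$x$ for all $s$ outside a polar set, hence for almost every $s\in[0,1]$.
This is true for almost every $x$. We conclude by Fubini's theorem.
\end{proof}

\section{Remarks and extensions}\label{sec:rem}

Part (a) covers more than projective embeddings. Let $X$ have genus at
least $2$, and let $(\theta_j)$ be any basis of holomorphic one-forms.
The metric $i\sum\theta_j\wedge\bar\theta_j$ is rational. The proof of
part (a) shows that every rational metric in genus at least $2$ has a
turning point. In particular the canonical metric induced by the
Jacobian is of factorial type.

Proposition \ref{pro:crit} also applies to metrics that are not rational.
Let $X=\C/\Lambda$, and let $g$ be a positive non-constant trigonometric
polynomial. Its polarization is a Laurent polynomial on
$\C^2/\Lambda\cong(\C^*)^2$. It is not a monomial, so it has zeros. No
line $x={\rm const}$ or $y={\rm const}$ consists of zeros, since such a
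line meets the diagonal. Hence there are turning points, and $g$ is of
factorial type.

The exclusion of $r=-2$ is necessary, because that model has constant
curvature. The proof breaks down at lemma \ref{lem:half}. For $r=-2$ we
have $\Phi=t-1-\log t$, whose critical values fill $2\pi i{\mathbb Z}$
and do not lie on one side of a line through $0$.

Three questions are not answered here.
\begin{itemize}
\item Does every real analytic metric with a convergent expansion on a
compact Riemann surface have constant curvature? Our method needs a
continuation of the polarization that reaches a turning point.
\item Is every projective submanifold with a convergent expansion
homogeneous? By proposition \ref{pro:proj}, a non-linear one satisfies
$T_x^\perp\cap X\ne\emptyset$ for all $x$. In that situation the
projections $\pi_x$ may contract the zero divisor of $\det g$, and other
local models would be needed.
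\item Can a metric of factorial type have points at which the expansion
converges? We only show that these points lie in a pluripolar subset of
the complexification.
\end{itemize}

\end{document}
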